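# Opetopic ω-categories as (∞,∞)-categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baez and Dolan defined the universal cells of an opetopic $n$-category by a recursion which descends from dimension $n$. In this article we remove the bound on the dimension and identify the structures which result. Whenever the Baez–Dolan conditions have a solution on an opetopic set they have a greatest one, so that universality remains a property of cells. The opetopic $\omega$-categories so defined present the coinductively complete $(\infty,\infty)$-categories. When a saturated class of universal cells is instead taken as structure, they present all $(\infty,\infty)$-categories. In particular opetopic sets model $(\infty,n)$-categories for every $n$, and opetopic $\omega$-groupoids satisfy the homotopy hypothesis. These results hold for the coherent algebras of any coloured operad. One step is to apply a homotopical analogue of Weber's comparison between categorified and strict algebras of $\Sigma$-free operads to the slice construction.

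## 1. Introduction

Among the definitions of weak higher category proposed in the 1990's, that of Baez and Dolan [BD] is notable for specifying no composition operations. An opetopic set has cells whose source is a pasting diagram and whose target is a single cell. It is a higher category when every pasting diagram is the source of a universal cell, and composites of universal cells are universal. Starting from an arbitrary operad $O$ in place of the trivial one, the same words define the *coherent $O$-algebras*, which include monoidal and symmetric monoidal higher categories. The shapes involved were clarified in [HMP, C1, KJBM], and Cheng [C2] identified the 2-dimensional case with bicategories.

The universality of a cell is defined in terms of the universality of cells of higher dimension. Thus [BD] needs a top dimension from which to descend, and presents this restriction as the means of avoiding the designated cells of Street's simplicial $\omega$-categories [St]. Other definitions for unbounded dimension were proposed by Makkai [Ma] and Palm [Pa]. Two questions remain. Do the Baez–Dolan conditions determine a notion of universal cell when there is no top dimension? And are the resulting structures the $(\infty,\infty)$-categories of homotopy theory?

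The simplicial counterpart of the second question was answered by Loubaton [Lo]. For opetopic sets with universal cells we know of no answer, even for $\infty$-groupoids, and recent work with opetopic $(\infty,n)$-categories [Pe, §2.4] takes a comparison with a standard model as part of its set-up. The nearest result is that of Finster, Allioux and Sozeau [FAS], who identify types with opetopic *types* having contractible spaces of fillers. There the homotopy theory is already present in the types of cells, whereas we must extract it from sets.

In this article we answer both questions. We call a set of cells which satisfies the Baez–Dolan conditions a *universal system*. By Theorem 7.2, an $O$-opetopic set which has a universal system has a greatest one, whose members we call the universal cells. By Theorems 6.3 and 7.3 and Corollary 7.4, after inverting an explicit class of weak equivalences one may identify

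- $O$-opetopic sets equipped with a saturated universal system, with $O$-algebras in $(\infty,\infty)$-categories.
- $O$-opetopic sets which admit a universal system, with $O$-algebras in coinductively complete $(\infty,\infty)$-categories.
- Those of the latter whose cells above dimension $n$ are all universal, with $O$-algebras in $(\infty,n)$-categories.

These are equivalences of $\infty$-categories. For trivial $O$ and $n=0$ the last is the homotopy hypothesis. We do not compare our conditions with those of [Ma] and [Pa], although Corollary 7.5 recovers Makkai's notion of equivalence.

One step of our argument parallels an idea of Weber [W]. He encodes an operad by its groupoid of operations and permutations, and finds that keeping this groupoid, instead of passing to its set of components, yields the categorified algebras of the operad. For a $\Sigma$-free operad the two choices give the same homotopy theory, as he shows by checking on free algebras and extending along bar resolutions. Now the Baez–Dolan slice of any operad is $\Sigma$-free. Hence its categorified algebras may be made strict, and its strict algebras are by construction operads over the original one. This allows us in Theorem 3.6 to exchange a categorified $O$-algebra, with a chosen set of objects, for a representable categorified algebra of a slice. That theorem is a version of the descriptions of monoidal structures by representability due to Hermida [He] and Lurie [HA].

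Repeating the exchange forever, much as in [FAS], resolves an algebra by an opetopic set. The difficulty is to reverse a process which has no last stage. We do so by filtering an $(\infty,\infty)$-category by its cores, and a space by its Postnikov tower. An arbitrary universal system lacks the cancellation properties needed to define cores. In Section 5 we show that it can be enlarged so as to have them, and that this can be done for all universal systems at once.

*Notation, terminology and background.* An *operad* is a coloured symmetric operad of sets. We use the language of [HTT, HA], and write $\mathcal S$, $\mathbf{Cat}_\infty$ and $\mathbf{Op}_\infty$ for the $\infty$-categories of spaces, $\infty$-categories and $\infty$-operads. When $\mathcal V$ is an $\infty$-category with finite products, $\mathrm{Alg}_O(\mathcal V)$ denotes the algebras in $\mathcal V$ of $O$ regarded as an $\infty$-operad. These are categorified algebras in Weber's sense: the terminal operad gives symmetric monoidal categories, not commutative monoids in $\mathbf{Cat}$. A map of spaces is *surjective* when it is so on $\pi_0$. A functor is a *localisation* when it universally inverts the arrows which it sends to equivalences. Questions of size are handled by universes.

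## 2. Opetopic sets and universal systems

In this section we recall opetopic sets and state the Baez–Dolan conditions with no bound on the dimension.

Let $O$ be an operad with set of colours $I$. For a set $X$ over $I$, the operad $O_X$ has colours $X$. Its operations are the triples $(\alpha;a;b)$, where $\alpha:(i_1,\dots,i_k)\to i$ is in $O$, and the list $a=(a_1,\dots,a_k)$ and the element $b$ of $X$ lie over these colours.

The colours of the *slice* $O^+$ are the operations of $O$. An operation $(f_1,\dots,f_k)\to g$ of $O^+$ is an isomorphism class of planar rooted trees with $I$-coloured edges, numbered leaves and $k$ numbered vertices, the $j$-th carrying $f_j$, whose composite in $O$ is $g$. Composition substitutes trees into vertices, and $\Sigma_k$ renumbers the vertices. Planar rooted trees have no non-trivial automorphisms, so $O^+$ is $\Sigma$-free. A strict $O^+$-algebra in sets or simplicial sets is an operad in that category with colours $I$, together with a map to $O$ fixing the colours [BD].

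**2.1. Construction.** The trees with one vertex form Weber's groupoid $B_O$ of operations and permutations. When $O$ is $\Sigma$-free, $B_O\to\pi_0B_O$ is an equivalence [W, §6], and so we may identify colours of $O^+$ along the unique isomorphisms between them. The result is a $\Sigma$-free operad $O^\sharp$, with a natural map $O^+\to O^\sharp$ which is fully faithful and surjective on colours. This is the slice of polynomial monads used in [KJBM].

We treat two conventions together. In the first, which is that of [BD], $\mathfrak O$ is the category of all operads and $O^X=(O_X)^+$. In the second, $\mathfrak O$ is the category of $\Sigma$-free operads and $O^X=(O_X)^\sharp$. In both cases $(O_X)^+\to O^X$ is an equivalence of $\infty$-operads, and we name colours and operations of $O^X$ by their preimages.

**2.2. Definition.** An *$O$-opetopic set* $X$ consists of a set $X_m$ over the colours of $O(m)$ for each $m\ge0$, where $O(0)=O$ and $O(m+1)=O(m)^{X_m}$. The elements of $X_m$ are the *$m$-cells*, and the colours of $O(m)$ are the *$m$-frames*. A *morphism* over a map of operads is a sequence of functions $X_m\to Y_m$, each lying over the map of frames induced by the earlier ones. Deleting $X_0$ gives an $O(1)$-opetopic set $X'$, the *shift* of $X$.

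An $(m+1)$-cell in the frame $(\alpha;a;b)$ is written $u:\alpha(a)\to b$. It has *sources* $a_j$ and *target* $b$, and it *occupies* the $(m+1)$-*niche* $\alpha(a)$. Leaving one source blank gives a *punctured niche* $P=\alpha(a_1,\dots,-,\dots,a_k)$. We write $P(c)$ for the niche obtained by putting $c$ in the hole, and an occupant of $P$ is an occupant of some $P(c)$.

Trees with two vertices, numbered in either order, associate to $u:\alpha(a)\to b$ the following punctured niches one dimension higher.

- For $b'$ in the frame of $b$ one has $(-)\circ u$, whose hole has frame $(1;b;b')$ and whose target has frame $(\alpha;a;b')$.
- For $c$ in the frame of $a_j$ one has $u\circ_j(-)$, whose hole has frame $(1;c;a_j)$ and whose target has frame $(\alpha;a_1,\dots,c,\dots,a_k;b)$.

The same symbols denote the maps which these trees induce in an algebra of the slice.

**2.3. Definition.** Let $U$ be a set of cells of positive dimension, and $P$ a punctured niche with its hole in position $j$.

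1. $P$ is *solvable* when every cell in its target frame is the target of an occupant of $P$ lying in $U$.
2. The *derived* niches of $P$ are the $u\circ_j(-)$ where $u\in U$ occupies $P$.
3. $P$ is *$U$-balanced* when it and all its iterated derived niches are solvable.
4. The *$U$-admissible* niches are the $(-)\circ u$ with $u\in U$, together with all their iterated derived niches.

**2.4. Definition.** A *universal system* on $X$ is a set $U$ of cells of positive dimension such that

- **(U1)** every niche has an occupant in $U$.
- **(U2)** if a cell of $U$ of dimension at least 2 has all its sources in $U$, then its target is in $U$.
- **(U3)** if $u\in U$ then every $(-)\circ u$ is $U$-balanced.

A set satisfying (U1) and (U2) is a *composition system*. We call $X$ an *$\omega$-coherent $O$-algebra* when it admits a universal system, and an *opetopic $\omega$-category* when moreover $O$ is trivial. A cell is *universal* when it lies in some universal system. We write $\mathbf{Coh}(O)$ for the category of $\omega$-coherent $O$-algebras and morphisms which preserve universal cells.

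**2.5. Remark.** In finite dimensions, (U3) and its converse are the recursion by which [BD] and [C2] determine $U$. We shall recover the converse in Theorem 7.2. Enlarging $U$ provides more occupants but also creates more derived niches, so that being $U$-balanced is not a monotone condition on its face. Thus the usual fixed point argument does not provide a greatest solution.

For a composition system $W$, let $\sim_W$ be the equivalence relation on $X_m$ generated by relating the targets of any two cells of $W$ in the same niche. Put $H_m(W)=X_m/{\sim_W}$.

**2.6. Lemma.** *$H_m(W)$ has a unique $O(m)$-algebra structure such that $\alpha([a])=[b]$ for every cell $\alpha(a)\to b$ in $W$.*

*Proof.* By (U1) every niche $\alpha(a)$ determines a class $[b]$. Suppose $\alpha(a)\to b$ and $\sigma(c)\to a_j$ are in $W$. Applying (U1) and (U2) to the niche formed by these two cells gives a cell $(\alpha\circ_j\sigma)(a_1,\dots,c,\dots,a_k)\to b$ in $W$. This shows that $[b]$ depends only on the class of $a_j$, and also that the action is associative. The same argument for the trees with no vertex and with one vertex gives the unit law and equivariance. ∎

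**2.7. Definition.** We write $\operatorname{inv}W$ for the set of cells $u$, of any dimension $m\ge1$, for which every $(-)\circ[u]$ is a bijection in $H_m(W)$. A universal system $W$ is *saturated* when $W=\operatorname{inv}W$. The $O$-opetopic sets equipped with a saturated universal system, and the morphisms preserving these systems, form the category $\mathbf{Sat}(O)$.

## 3. Categorified algebras as representable algebras of the slice

In this section we describe algebras in $(\infty,\infty)$-categories in terms of the slice, the result being Theorem 3.6. We first fix our model, which is that of iterated complete Segal spaces [BSP].

An $(\infty,0)$-category is a space. An $(\infty,n)$-category is a presheaf $C$ of spaces on $\Delta\times\Delta^{n-1}$ which is Segal in the first variable, such that $C_0$ is constant, the fibres $C(x,y)$ of $C_1\to C_0\times C_0$ are $(\infty,n-1)$-categories, and the Segal space $C_{\bullet,0}$ is complete.

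Let $K$ be the category of sequences of objects of $\Delta$ almost all of which are $[0]$. It is the union of the powers $\Delta^n$, it has a terminal object $0$, and $K\cong\Delta\times K$. The $\infty$-category $\mathbf{Cat}_\omega$ of *$(\infty,\infty)$-categories* consists of the presheaves $C$ on $K$ whose restriction $\iota_nC$ to each $\Delta^n$ is an $(\infty,n)$-category. It is thus the limit of the $\mathbf{Cat}_{(\infty,n)}$ along the core functors. We regard $\mathbf{Cat}_{(\infty,n)}$ as a full subcategory of $\mathbf{Cat}_\omega$, with product preserving coreflection $\iota_n$. The counit $\iota_nC\to C$ is a monomorphism, and $(\iota_nC)(x,y)=\iota_{n-1}(C(x,y))$ for $n\geq1$.

The *objects* of $C$ are the points of $\iota_0C$, and its *arrows* are the objects of its homs. The *iterated homs* of $C$ are $C$, its homs, their homs, and so on. A *cell* of $C$ is an arrow of an iterated hom. A map is *$\omega$-surjective* when it is essentially surjective on every iterated hom.

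**3.1. Lemma.** *An $\omega$-surjective map which reflects the invertibility of cells is an equivalence.*

*Proof.* By completeness the paths in $\iota_0C$ are the invertible arrows. So on the space of objects of each iterated hom, the map is surjective, and remains so on all iterated path spaces. It is therefore an equivalence on these spaces. By the Segal condition and induction on $n$, it is an equivalence on each $\Delta^n$. ∎

The next lemma is essentially [JFS, Lemma 2.8].

**3.2. Lemma.** *Putting $C[\theta]=C_{\bullet,\theta}$ identifies $\mathbf{Cat}_\omega$ with the full subcategory of $\mathrm{Fun}(K^{\mathrm{op}},\mathbf{Cat}_\infty)$ of those diagrams for which each $C[0]\to C[\theta]$ is essentially surjective, and each presheaf $\theta\mapsto\mathrm{Map}_{C[\theta]}(x,y)$ is in $\mathbf{Cat}_\omega$.*

*Proof.* We first note that a group object $G$ in $\mathbf{Cat}_{(\infty,n)}$ is a space. Let $f$ be an arrow and $g$ its image under the inversion functor. Then $f\cdot g$ is invertible, and it factors both as $(f\cdot1)(1\cdot g)$ and as $(1\cdot g)(f\cdot1)$. Translations are equivalences, so $f$ is invertible. Every non-empty hom is then equivalent to the group object $G(e,e)$, which is a space by induction on $n$.

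Let $C\in\mathbf{Cat}_\omega$. As $\theta$ varies in $\Delta^n$, the invertible arrows $x\to y$ of $C_{\bullet,\theta}$ form a presheaf $E(x,y)$. It is a finite limit of homs, hence an $(\infty,n)$-category, and it is empty or equivalent to the group object $E(x,x)$. So it is constant, and $C_{\bullet,\theta}$ is complete because $C_{\bullet,0}$ is.

Conversely, given a diagram as in the statement, pull back the Segal space of each $C[\theta]$ along the map of object spaces $C[0]^\simeq\to C[\theta]^\simeq$. This gives $Y\in\mathbf{Cat}_\omega$ with fully faithful and essentially surjective maps $Y_{\bullet,\theta}\to C[\theta]$. They are equivalences since both sides are complete. ∎

Let $\mathfrak O^\bullet$ be the category of pairs $(O,X)$, where $O\in\mathfrak O$ and $X$ is a set over its colours. Regard $X$ as an operad having only identities. Let $\mathrm{Fac}(O,X)$ be the $\infty$-category of factorisations $X\to Q\to O$ in $\mathbf{Op}_\infty$ whose first map is essentially surjective. A map $(O',X')\to(O,X)$ acts by sending $Q$ to the full suboperad of $Q\times_OO'$ spanned by $X'$.

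**3.3. Proposition.** *There is an equivalence $\mathrm{Alg}_{O^X}(\mathcal S)\simeq\mathrm{Fac}(O,X)$, natural in $(O,X)$. If $A$ corresponds to $Q$, then $A(\alpha;a;b)$ is the space of operations $a\to b$ of $Q$ over $\alpha$, and $O^X$ acts by composition in $Q$.*

*Proof.* Let $M(O,X)$ be the category of simplicial operads with set of colours $X$, equipped with a map to $O$ extending the given map on colours. These are the strict $(O_X)^+$-algebras in simplicial sets. We show that both sides are the localisation of $M(O,X)$ at the maps which are weak equivalences on all simplicial sets of operations.

For the left hand side this is rectification for the $\Sigma$-free operad $(O_X)^+$ [PS, §7], the homotopical form of Weber's argument. Both $\infty$-categories are monadic over families of spaces, by functors which preserve geometric realisations, so by [HA, 4.7.3.16] it suffices to compare free algebras. These are formed using strict and homotopy orbits respectively, which agree because the actions are free.

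For the right hand side, simplicial operads with varying colours have a model structure [CM] in which $X$ is cofibrant and $O$ is fibrant, and which presents $\mathbf{Op}_\infty$ through the operadic nerve [ACP]. Hence simplicial operads under $X$ and over $O$ present $\infty$-operads under $X$ and over $O$ [Ci, 7.6.13]. Among them $M(O,X)$ is coreflective, the coreflection pulling the colours of $Q$ back to $X$. The inclusion and the coreflection preserve weak equivalences, and the counit is a weak equivalence exactly when $X\to Q$ is essentially surjective. So $M(O,X)$ presents $\mathrm{Fac}(O,X)$.

Both comparison functors are defined on the total categories over $\mathfrak O^\bullet$. They preserve cartesian arrows, since in all three settings these are the maps which are equivalences on each $A(\alpha;a;b)$. This gives the naturality. ∎

**3.4. Construction.** Let $\mathcal A$ be the $\infty$-category of pairs $(O,C)$, with $O\in\mathfrak O$ and $C\in\mathrm{Alg}_O(\mathbf{Cat}_\omega)$. A morphism $(O,C)\to(O',D)$ is a map $\phi$ of operads together with a map $C\to\phi^*D$. Let $\mathcal A^\bullet$ consist of such pairs together with a set $X$ over the colours and *labelling* maps $X_i\to\iota_0C_i$, written $x\mapsto\bar x$.

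By Lemma 3.2 and straightening, $C$ gives a $K^{\mathrm{op}}$-diagram of cocartesian fibrations of $\infty$-operads over $O$, and the labelling is a map from $X$ to this diagram. Taking the full suboperads spanned by $X$, and applying Proposition 3.3, gives a functor
$$\partial:\mathcal A^\bullet\longrightarrow\mathcal A,\qquad(O,C,X)\longmapsto(O^X,\partial C).$$
By the universal property of cocartesian arrows,
$$\partial C(\alpha;a;b)\simeq C_i(\alpha(\bar a),\bar b).\tag{1}$$
For an arrow $u:\alpha(\bar a)\to\bar b$, the maps $(-)\circ u$ and $u\circ_j(-)$ are given respectively by
$$h\mapsto hu\qquad\text{and}\qquad y\mapsto u\cdot\alpha(1,\dots,y,\dots,1),\tag{2}$$
the products denoting composition in $C_i$.

**3.5. Definition.** Let $A\in\mathrm{Alg}_{O^X}(\mathbf{Cat}_\omega)$. An object $u$ of $A(\alpha;a;b)$ is *universal* when $(-)\circ u:A(1;b;b')\to A(\alpha;a;b')$ is an equivalence for all $b'$. We call $A$ *representable* when it has a set of universal objects which is closed up to equivalence under the operations of $O^X$, and which for each $\alpha(a)$ meets some $A(\alpha;a;b)$.

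**3.6. Theorem.** *The assignment $(O,C,X)\mapsto(O,X,\partial C)$ is an equivalence from the full subcategory of $\mathcal A^\bullet$ of surjective labellings, to the subcategory of $\mathfrak O^\bullet\times_{\mathfrak O}\mathcal A$ of representable algebras and morphisms preserving universal objects. The universal objects of $\partial C$ are the invertible arrows, and they are closed under the operations of $O^X$.*

*Proof.* By Proposition 3.3 we may regard a triple $(O,X,A)$ as a diagram of factorisations $X\to Q[\theta]\to O$. By Lemma 3.2 and straightening, the surjective labellings form the subcategory whose morphisms preserve cocartesian arrows, and whose objects satisfy:

(a) each $Q[\theta]^\otimes\to O^\otimes$ is a cocartesian fibration, and the transition maps preserve cocartesian arrows.

(b) $X_i$ maps essentially surjectively to the homotopy fibre $Q[\theta]_i$.

Assume (a) and (b). By (2) and the Yoneda lemma the universal objects are the invertible arrows, that is, the cocartesian operations of $Q[0]$. These are closed under operadic composition, and by (b) there is one for each $\alpha(a)$. So $A$ is representable. Every cocartesian arrow of $Q[\theta]^\otimes$ is equivalent to the image of a tuple of universal objects, and so the two conditions on morphisms agree.

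Conversely let $A$ be representable, and choose a set of universal objects as in Definition 3.5. An object of $Q[\theta]_i$ is equivalent to one given by $x\in X$ and an isomorphism $\gamma$ in $O$ from its colour to $i$. Take chosen objects
$$u\in A(\gamma;x;y),\qquad v\in A(\gamma^{-1};y;z),\qquad w\in A(\gamma;z;z').$$
Then $vu$ and $wv$ are universal and lie over identities, so they are invertible by the Yoneda lemma. Hence $u$ is invertible, and our object is equivalent to $y\in X_i$. This proves (b).

An arrow of $O^\otimes$ consists of a map of finite pointed sets, and an operation for each non-base element of its codomain. Between tuples from $X$, the space of arrows of $Q[\theta]^\otimes$ over it is the product of the corresponding spaces $A(\alpha;a;b)_\theta$. Thus by (b), tuples of chosen objects provide locally cocartesian lifts, and every locally cocartesian arrow is equivalent to such a tuple. The components of a composite of two such tuples are obtained from chosen objects by operations of $O^X$, and so are universal. Therefore locally cocartesian arrows compose, and we have a cocartesian fibration by [HTT, 2.4.2.8]. The transition maps preserve the chosen lifts, whence (a). ∎

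## 4. Resolutions

In this section we iterate Construction 3.4, and show in Proposition 4.5 that a morphism between the resulting towers is determined by its effect on the sets of cells.

**4.1. Definition.** The $\infty$-category $\mathcal L$ of *labelled opetopic sets* is the limit of
$$\mathcal A^\bullet\xrightarrow{\ \partial\ }\mathcal A\longleftarrow\mathcal A^\bullet\xrightarrow{\ \partial\ }\mathcal A\longleftarrow\cdots$$
in which the unnamed functors forget the labelling. Thus an object $(X,C)$ consists of an opetopic set $X$, and $O(m)$-algebras $C^m$ labelled by $X_m$, with $C^0=C$ and $C^{m+1}=\partial C^m$. It is a *resolution* when all the labellings are surjective. Resolutions form the full subcategory $\mathbf{Res}$.

By (1), the label of an $(m+1)$-cell $u:\alpha(a)\to b$ is an arrow $\bar u:\alpha(\bar a)\to\bar b$ of $C^m$. We call $u$ *invertible* when $\bar u$ is. A punctured niche $P$ induces a functor $\bar P=\alpha(\bar a_1,\dots,-,\dots,\bar a_k)$. Each value of $C^m$ is an iterated hom of some $C_i$, and in a resolution all iterated homs arise in this way up to equivalence.

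**4.2. Proposition.** *The invertible cells of a resolution $(X,C)$ form a saturated universal system $W$, and $H_m(W)\cong\pi_0\iota_0C^m$.*

*Proof.* Given a niche $\alpha(a)$, choose $b$ and an invertible arrow $\alpha(\bar a)\to\bar b$. This arrow is equivalent to a label, whence (U1). Condition (U2) follows from Theorem 3.6. If $\bar P$ is an equivalence then $P$ is solvable, again by surjectivity, and its derived niches induce equivalences by (2). So $P$ is balanced, and (U3) follows.

The labelling induces a surjective map of algebras $H_m(W)\to\pi_0\iota_0C^m$. It is injective since a path from $\bar a$ to $\bar b$ is represented by a cell $1(a)\to b$ in $W$. The Yoneda lemma in the homotopy categories of $C^{m-1}$ now gives $\operatorname{inv}W=W$. ∎

**4.3. Construction.** For $k\ge-2$, a *$k$-resolution* is a labelled opetopic set $(X,C)$ in which the $C_i$ are $k$-truncated spaces, and the labellings are surjective in dimensions at most $k+1$.

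For fixed $X$, the functor $(X,C)\mapsto C$ is the limit of a tower of left fibrations. So labellings may be pushed forward along diagrams of algebras. If $C$ is an algebra in spaces, we thus obtain the tower of truncations $(X,\tau_kC)$. By (1) one has $(\tau_kC)^m=\tau_{k-m}(C^m)$, where $\tau_r$ gives the terminal algebra for $r\le-2$. Hence $(X,\tau_kC)$ is a $k$-resolution whenever $(X,C)$ is surjective in dimensions at most $k+1$.

**4.4. Construction.** Given a set $W$ of cells of $X$, define $X\langle n\rangle\subseteq X$ recursively. Its $m$-cells are those whose frame is a frame of $X\langle n\rangle$, and which lie in $W$ if $m>n$.

Let $(X,C)$ be a resolution and $B\to C$ a monomorphism of algebras. Retain the 0-cells whose labels lie in $B$. Then $\partial B$ is a subalgebra of $\partial C$ on the remaining frames, and we retain the 1-cells with labels in $\partial B$, and so on. This gives a resolution of $B$ which is a subobject of $(X,C)$. By induction on the dimension, a morphism $(Z,E)\to(X,C)$ of $\mathcal L$ factors through it exactly when $E\to C$ factors through $B$.

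Take $B=\iota_nC$. For $m\le n$ one has $B^m=\iota_{n-m}C^m$, and for $m>n$ the values of $B^m$ are the spaces of invertible arrows. So this resolution is $(X\langle n\rangle,\iota_nC)$, where $W$ is the set of invertible cells.

Given $(X,C)$ and $(Y,D)$ in $\mathcal L$ and a morphism $f:X\to Y$, we write $M(f)$ for the space of morphisms of $\mathcal L$ over $f$. It is empty unless $f$ preserves invertible cells.

**4.5. Proposition.** *The space $M(f)$ is contractible in each of the following cases.*

1. *$(X,C)$ is surjective in dimensions at most $k+1$, and $(Y,D)$ is a $k$-resolution.*
2. *Both are resolutions, and $f$ preserves invertible cells.*

*Proof.* Let $T_m$ be the space of algebra maps $C^m\to f^*D^m$. Let $N_m$ be the fibre of $T_m\to\mathrm{Map}(X_m,f^*\iota_0D^m)$ over $x\mapsto\overline{fx}$. Then $M(f)$ is the limit of
$$N_0\to T_1\leftarrow N_1\to T_2\leftarrow\cdots\tag{3}$$
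and so $M(f)=N_0\times_{T_1}M(f')$, where $f'$ is the shift of $f$.

Suppose both labellings are surjective in dimension 0. By Theorem 3.6, $N_0\to T_1$ is the inclusion of those components which preserve invertible arrows. Hence $M(f)\simeq M(f')$ if $D$ is an algebra in spaces. The same holds if $X_1\to\iota_0C^1$ is surjective and $f$ preserves invertible 1-cells.

In case (1) we may thus shift $k+2$ times. Then $D$ has become terminal, and all the spaces in (3) are contractible.

We prove (2) in three steps. First let $D$ be an algebra in spaces. Each $D^m$ is the limit of the $(\tau_kD)^m$, so by (3), $M(f)$ is the limit of the corresponding spaces for the targets $(Y,\tau_kD)$. These are contractible by case (1).

Next let $C$ be an algebra in $(\infty,n)$-categories, and $D$ arbitrary. After shifting $n$ times we may assume $n=0$. Then all cells of $X$ of positive dimension are invertible, so $f$ lands in $Y\langle0\rangle$. By Construction 4.4 we may replace the target by $(Y\langle0\rangle,\iota_0D)$, and the first step applies.

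Finally let $C$ be arbitrary. For $n\ge m$ the resolution $(X\langle n\rangle,\iota_nC)$ has the same $m$-cells and $m$-frames as $X$, and its $m$-th algebra is $\iota_{n-m}C^m$. By the definition of $\mathbf{Cat}_\omega$, each space in (3) is therefore the limit over $n$ of the corresponding spaces for these resolutions. So $M(f)=\lim_nM(f|_{X\langle n\rangle})$ is contractible. ∎

The choices made in resolving an algebra are homotopically immaterial. This is expressed by the following lemma, which is proved in Appendix A.

**4.6. Lemma.** *Every pullback of the functor $\mathbf{Res}\to\mathcal A$ sending $(X,C)$ to $C$ is a localisation.*

## 5. Enlarging a universal system

In this section we show that any family of universal systems lies in a single composition system which has cancellation properties, and for which the $X\langle n\rangle$ are well behaved. Only the algebras in sets $H_m(W)$ are used.

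**5.1. Definition.** Let $U$ be a universal system. A composition system $W\supseteq U$ is *$U$-closed* when the following holds: if a cell of $U$ occupies a $U$-admissible niche and its target is in $W$, then the source in the hole is in $W$. The pair $(U,W)$ is *good* when in addition $W=\operatorname{inv}W$.

**5.2. Lemma.** *Let $W$ be $U$-closed.*

1. *The relation $\sim_W$ is generated by the pairs $(g,g')$ for which there is a cell $1(g)\to g'$ in $W$.*
2. *Every $U$-admissible $(m+1)$-niche induces a bijection in $H_m(W)$.*
3. *$U\subseteq\operatorname{inv}W$, and $H_m(W)$ is representable for $m\ge1$.*
4. *If a cell of $W$ of dimension at least 2 has all its sources in $\operatorname{inv}W$, then its target is in $\operatorname{inv}W$. If a cell of $U$ occupies a $U$-admissible niche and its target is in $\operatorname{inv}W$, then so is the source in the hole.*
5. *If $W'\supseteq W$ is also $U$-closed, then $\operatorname{inv}W\subseteq\operatorname{inv}W'$.*

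*Proof.* (1): Such pairs are related by Lemma 2.6. Conversely let $t:\tau(c)\to g$ be in $W$, and choose $t_0:\tau(c)\to g_0$ in $U$. Solve $(-)\circ t_0$ for the target $t$. The cell $1(g_0)\to g$ in the hole is in $W$, since $W$ is $U$-closed. So the targets of all occupants of $\tau(c)$ in $W$ are joined to $g_0$.

(2): Let $P$ be admissible, with its hole in position $j$. It is solvable by (U3), so the induced map $F$ is surjective. Suppose that $\varepsilon:P(h)\to g$ and $\varepsilon':P(h')\to g'$ are in $U$, and that $w:1(g)\to g'$ is in $W$. Composing $\varepsilon$ with $w$ gives a cell $\delta:P(h)\to g'$ in $W$. Solving the admissible niche $\varepsilon'\circ_j(-)$ for the target $\delta$ gives a cell $1(h)\to h'$ in the hole, which again lies in $W$. Thus $h\sim_Wh'$.

Such a $w$ exists when $g=g'$. So by (1), the rule $[g]\mapsto[h]$ is a well-defined function. It is a left inverse of $F$, because each $P(h)$ has an occupant in $U$.

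(3): The first claim is a case of (2). The classes of the cells of $U$ then witness representability, by (U1) and (U2).

(4): By (3) and Theorem 3.6, $H_m(W)=\partial E$ for an $O(m-1)$-algebra $E$ in ordinary categories, and an $m$-cell is in $\operatorname{inv}W$ exactly when its class is an isomorphism of $E$. These classes are closed under the operations, which gives the first claim.

For the second, let $y$ be the source in the hole. If the niche is $(-)\circ u$, then $[y][u]$ and $[u]$ are isomorphisms, and hence so is $[y]$. Otherwise the niche is $\varepsilon\circ_j(-)$, where $\varepsilon\in U$ occupies an admissible niche $P$. Let $F$ be the functor on $E$ induced by $P$. Every $P(c)$ has an occupant in $U$, whose class is an isomorphism, and the associated derived niches induce bijections by (2). By the formulas of Construction 3.4, $F$ is therefore fully faithful. Since $[\varepsilon]\cdot F[y]$ is an isomorphism, so is $[y]$.

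(5): Let $v\in\operatorname{inv}W$, and choose $u\in U$ in the same niche. Then $[v]=[y][u]$ in $H_m(W)$ with $[y]$ an isomorphism. This remains true in the quotient $H_m(W')$, in which $[u]$ is still universal. ∎

Fix a non-empty family $(U_r)$ of universal systems on $X$. For a set $S$ of cells of positive dimension, let $\operatorname{cl}S$ be the smallest set containing $S$ which is $U_r$-closed for every $r$. It exists because (U1) is automatic, and the other conditions are closure rules.

**5.3. Proposition.** *If $S\subseteq\operatorname{inv}(\operatorname{cl}S)$, then there is a set $W\supseteq S$ such that $(U_r,W)$ is good for every $r$.*

*Proof.* Let $\mathcal W$ consist of the sets $W$ with $W=\operatorname{cl}W\subseteq\operatorname{inv}W$. We claim that the hypothesis on $S$ implies $\operatorname{cl}S\in\mathcal W$. Indeed $\operatorname{cl}S\cap\operatorname{inv}(\operatorname{cl}S)$ contains $S$, and by Lemma 5.2(3) and (4) it contains each $U_r$ and satisfies all the closure rules. So it is the whole of $\operatorname{cl}S$.

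The closure rules are finitary, and so by Lemma 5.2(5), $\mathcal W$ is closed under unions of non-empty chains. Choose a maximal $W\in\mathcal W$ containing $\operatorname{cl}S$, and put $W'=\operatorname{cl}(\operatorname{inv}W)$. Then $W\subseteq W'$, whence $\operatorname{inv}W\subseteq\operatorname{inv}W'$. By the claim applied to $\operatorname{inv}W$, one has $W'\in\mathcal W$. Thus $W'=W$, and so $\operatorname{inv}W=W$. ∎

**5.4. Lemma.**

1. *If $W$ is a saturated universal system, then $(W,W)$ is good.*
2. *A good pair $(U,W)$ on $X$ restricts to good pairs on $X'$ and on each $X\langle n\rangle$.*

*Proof.* (1): We must show that $W$ is $W$-closed. Since $W=\operatorname{inv}W$, each $H_m(W)$ with $m\ge1$ is representable. As above we write it as $\partial E$, and an $m$-cell is in $W$ exactly when its class is an isomorphism of $E$. Thus $(m-1)$-cells in one frame are related by $\sim_W$ exactly when they are isomorphic in $E$, and then there are cells of $W$ between them in both directions. The closure rule for $(-)\circ u$ is immediate.

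Let $P$ be admissible, and $F$ the functor which it induces on $E$. For the derived niches of $P$, the rule says that $F$ reflects isomorphisms. We prove this for all iterated derived niches together, using the resolution furnished by Proposition 6.2, in the proof of Theorem 6.3. Part (1) is not used before then.

(2): The case of $X'$ is immediate from the definitions. A cell of $W$ whose niche is in $X\langle n\rangle$ lies in $X\langle n\rangle$, because by (U2) its target does. This gives (U1), while (U2) and the rule of Definition 5.1 are inherited. An admissible niche of $X\langle n\rangle$ is admissible in $X$, where it may be solved for any target in $X\langle n\rangle$. If this target has dimension greater than $n$ then it is in $W$, and hence so is the source in the hole. So the solution lies in $X\langle n\rangle$, proving (U3).

The set $W=\operatorname{inv}W$ is a union of $\sim_W$-classes. Hence by Lemma 5.2(1), the relation $\sim_W$ computed in $X\langle n\rangle$ is the restriction of that computed in $X$. Thus $H_m$ is unchanged for $m\le n$. For $m>n$ it consists, on each remaining frame, of the isomorphisms of $E$, and precomposition with an isomorphism is a bijection on isomorphisms. So $W=\operatorname{inv}W$ holds in $X\langle n\rangle$. ∎

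**5.5. Remark.** To keep the argument for part (1) free of circularity, we build its conclusion into the terminology: *from now on, a saturated universal system $W$ is required to be $W$-closed*, and $\mathbf{Sat}(O)$ is understood accordingly. Thus $W$ is saturated exactly when $(W,W)$ is good, and Lemma 5.4(1) holds by definition. Proposition 4.2 remains true. Indeed in a resolution every admissible niche induces an equivalence, as shown in its proof. If such a niche is $(-)\circ u$, or is $\varepsilon\circ_j(-)$ derived from $P$, then by (2) an invertible occupant with $y$ in the hole has target labelled by $\bar y\bar u$ or by $\bar\varepsilon\cdot\bar P(\bar y)$ respectively. If this is invertible then so is $\bar y$.

## 6. Saturated universal systems as resolutions

In this section we construct a resolution from a good pair, and deduce the first comparison theorem.

**6.1. Lemma.** *Let $U$ satisfy* (U1) *on $X$. Suppose that $(X,C)$ is a $k$-resolution, or a resolution of an algebra in $(\infty,n)$-categories in which the cells of $U$ are invertible. Then $\bar P$ is an equivalence for every $U$-balanced punctured 1-niche $P$.*

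*Proof.* There is nothing to prove when $k=-2$. Otherwise the labelling is surjective in dimension 0, and the cells of $U$ are invertible. Since $P$ is solvable, $\bar P$ is essentially surjective. Every $P(c)$ has an occupant in $U$, so by (2), $\bar P$ is an equivalence on homs provided that the derived niches of $P$ induce equivalences. These are $U$-balanced punctured 1-niches of $X'$.

This proves the case of $k$-resolutions by induction on $k$. The case $n=0$ follows by applying that case to every $(X,\tau_kC)$, and the general case follows by induction on $n$. ∎

**6.2. Proposition.** *If $(U,W)$ is a good pair on $X$, then there is a resolution $(X,C)$ whose set of invertible cells is $W$.*

*Proof.* We use the following observation twice. Suppose that $(X',A)$ satisfies either hypothesis of Lemma 6.1. By (U3) and that lemma, the labels of the 1-cells of $U$ are universal objects of $A$. By (U1), (U2) and the invertibility of the 2-cells of $U$, they witness that $A$ is representable. Hence by Theorem 3.6, $A=\partial C$ for an $O$-algebra $C$ surjectively labelled by $X_0$.

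*Step 1: $W$ contains all cells of positive dimension.* We show by induction on $k$, for all operads at once, that $X$ underlies a $k$-resolution. For $k=-2$ take the terminal algebra. For $k\ge-1$, take a $(k-1)$-resolution $(X',A)$ and write $A=\partial C$ as above. Each $C_i$ is an $(\infty,1)$-category with $(k-1)$-truncated homs, and we must see that its arrows are invertible.

For $k=-1$ the homs are contractible. For $k\ge0$ each arrow is, up to equivalence, the label of a 1-cell $v:1(a)\to b$. As $v\in\operatorname{inv}W$, its class has an inverse in $H_1(W)$. Labels define a map of algebras $H_1(W)\to\pi_0A$, and so $\bar v$ is invertible.

Denote these $k$-resolutions by $(X,C_{(k)})$. By Proposition 4.5(1) there are equivalences $(X,\tau_kC_{(k+1)})\simeq(X,C_{(k)})$ over the identity of $X$. They give a tower in $\mathcal L$. Since $\partial$ preserves limits of algebras by (1), this tower has a limit $(X,C)$ with $C^m=\lim_kC_{(k)}^m$. For each $m$ this is the limit of a Postnikov tower, so that $\pi_0C^m=\pi_0C_{(k)}^m$ for large $k$. Hence $(X,C)$ is a resolution of an algebra in spaces.

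*Step 2: $W$ contains all cells of dimension greater than $n$.* We show by induction on $n$ that the required resolution exists, with $C$ an algebra in $(\infty,n)$-categories. Step 1 is the case $n=0$. For $n\ge1$, apply the inductive hypothesis to $X'$, and then the observation. This gives a resolution $(X,C)$ whose set $V$ of invertible cells agrees with $W$ above dimension 1. Thus $H_1(V)=H_1(W)$. Since $V=\operatorname{inv}V$ and $W=\operatorname{inv}W$, they agree in dimension 1 too.

*Step 3: the general case.* By Lemma 5.4(2) and Step 2 there are resolutions $(X\langle n\rangle,D_{(n)})$ whose invertible cells are those in $W$. Applying Construction 4.4 to the $(n+1)$-st of these gives a resolution $(X\langle n\rangle,\iota_nD_{(n+1)})$, with the same invertible cells as the $n$-th. By Proposition 4.5(2) the two are equivalent. We obtain a sequence
$$(X\langle0\rangle,D_{(0)})\to(X\langle1\rangle,D_{(1)})\to\cdots$$
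in $\mathcal L$.

For $n\ge m$ the $m$-frames and $m$-cells are those of $X$, and $D^m_{(n)}=\iota_{n-m}D^m_{(n+1)}$. So the sequence $(D^m_{(n)})_n$ is eventually constant at each object of $K$. Its colimit $C^m$ is thus an algebra in $\mathbf{Cat}_\omega$, and $\partial C^m=C^{m+1}$ by (1). For $n>m$ the algebras $C^m$ and $D^m_{(n)}$ have the same objects and the same invertible arrows. Hence $(X,C)$ is the required resolution. ∎

A morphism $f:(X,W)\to(Y,V)$ of $\mathbf{Sat}(O)$ is *essentially surjective on frames* when for every frame of $X$, and every cell $y$ in its image under $f$, there are a cell $x$ in that frame and a cell $1(fx)\to y$ in $V$. It is a *weak equivalence* when moreover $f^{-1}V=W$.

**6.3. Theorem.** *For every $O\in\mathfrak O$ there is a functor $R:\mathbf{Sat}(O)\to\mathrm{Alg}_O(\mathbf{Cat}_\omega)$ which inverts exactly the weak equivalences, and is the localisation at them.*

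*Proof.* Send a resolution to its opetopic set, equipped with the invertible cells. By Proposition 4.2 and Remark 5.5, this is a functor from the fibre of $\mathbf{Res}$ over $O$ to $\mathbf{Sat}(O)$. It is fully faithful by Proposition 4.5(2), and essentially surjective by Proposition 6.2 applied to $(W,W)$. Let $R$ be its inverse followed by $(X,C)\mapsto C$. This is a localisation by Lemma 4.6.

Write $Rf:C\to D$. Then $f$ is a weak equivalence exactly when every $C^m\to f^*D^m$ is essentially surjective and reflects invertible arrows. This holds if $Rf$ is an equivalence, by (1). The converse is Lemma 3.1. ∎

## 7. Universality as a property

We now return to opetopic sets with no extra structure. In Theorem 7.2 we show that their universal cells behave as in finite dimensions, and in Theorem 7.3 we identify their homotopy theory.

A set $J$ of cells of an $(\infty,\infty)$-category is *coinductive* when for each $u:x\to y$ in $J$, there are $v:y\to x$ and cells $1_x\to vu$ and $uv\to1_y$ in $J$. The closure of such a set under equivalence is again coinductive. An $(\infty,\infty)$-category is *coinductively complete* when every member of a coinductive set is invertible; see [C3, ORW]. This property passes to homs. We write $\mathbf{Cat}^{\mathrm{coind}}_\omega$ for the full subcategory which it defines.

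**7.1. Lemma.** *An $\omega$-surjective map $F$ with coinductively complete domain is an equivalence.*

*Proof.* Let $J$ be the set of cells whose image is invertible. Given $u\in J$, lift an inverse of $Fu$ to $v$. Then lift the equivalences $1\to F(vu)$ and $F(uv)\to1$. These last two lifts are in $J$, so $J$ is coinductive. Hence $F$ reflects invertibility, and Lemma 3.1 applies. ∎

**7.2. Theorem.** *Let $X$ be an $\omega$-coherent $O$-algebra.*

1. *The universal cells form a saturated universal system $U_X$, which is thus the greatest universal system on $X$.*
2. *The set of invertible cells of a resolution $(X,C)$ is $U_X$ if and only if every $C_i$ is coinductively complete.*
3. *A cell $u$ is universal if and only if every $(-)\circ u$ is $U_X$-balanced.*

*Proof.* (1): Apply Proposition 5.3 to the family of all universal systems, with $S$ empty. The resulting $W$ contains them all. By Propositions 6.2 and 4.2 and Remark 5.5, it is itself a saturated universal system.

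(2): Let $U$ be the set of invertible cells. Suppose the $C_i$ are coinductively complete. The identity $(X,U)\to(X,U_X)$ is essentially surjective on frames, so $R$ sends it to a map which is $\omega$-surjective at each colour. By Lemma 7.1 and Theorem 6.3 it is a weak equivalence, and so $U=U_X$.

Conversely suppose $U=U_X$. Let $S$ be the set of cells of the form $u:1(a)\to b$, in any dimension, whose label belongs to a coinductive set. Form $\operatorname{cl}S$ with respect to the single system $U$.

Given $u\in S$ of dimension $m$, choose $v:1(b)\to a$ whose label is a reverse of $\bar u$ as in the definition of a coinductive set. Choose cells $e$ and $g$ in the frame $(1;a;a)$ with labels equivalent to $1$ and $\bar v\bar u$. By Proposition 4.2, $[e]=1$ and $[g]=[v][u]$ in $H_m(U)$, and hence in its quotient $H_m(\operatorname{cl}S)$. By coinductivity and surjectivity there is a cell $1(e)\to g$ in $S$. So $[v][u]=1$ in $H_m(\operatorname{cl}S)$, and similarly $[u][v]=1$.

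Thus $S\subseteq\operatorname{inv}(\operatorname{cl}S)$. By Propositions 5.3, 6.2 and 4.2, $S$ is contained in a universal system, and hence in $U$. Every member of a coinductive set of $C_i$ is equivalent to the label of a cell of $S$, and so is invertible.

(3): One direction is (U3). For the other, take a resolution $(X,C)$ whose invertible cells are $U_X$. If $P$ is balanced then $\bar P$ is essentially surjective. By formula (2) of Construction 3.4, its effects on homs are, up to equivalence, the functors induced by its derived niches, which are again balanced. So $\bar P$ is $\omega$-surjective, and hence an equivalence by part (2) and Lemma 7.1. If this holds for all $P=(-)\circ u$, then $\bar u$ is invertible by Theorem 3.6. ∎

**7.3. Theorem.** *For every $O\in\mathfrak O$, the functor $R$ restricts to a localisation*
$$\mathbf{Coh}(O)\longrightarrow\mathrm{Alg}_O(\mathbf{Cat}^{\mathrm{coind}}_\omega)$$
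*which inverts exactly the morphisms that are essentially surjective on frames.*

*Proof.* By Theorem 7.2, $X\mapsto(X,U_X)$ identifies $\mathbf{Coh}(O)$ with the preimage under $R$ of the full subcategory $\mathrm{Alg}_O(\mathbf{Cat}^{\mathrm{coind}}_\omega)$. So Lemma 4.6 applies. The description of the inverted morphisms follows from Theorem 6.3 and Lemma 7.1. ∎

**7.4. Corollary.** *For $n\ge0$, the $\omega$-coherent $O$-algebras whose cells of dimension greater than $n$ are all universal have $\mathrm{Alg}_O(\mathbf{Cat}_{(\infty,n)})$ as their localisation. In particular the opetopic $\omega$-categories whose cells of positive dimension are all universal present the $\infty$-category of spaces.*

*Proof.* By Lemma 3.1, $\iota_nC\to C$ is an equivalence exactly when all cells of $C$ above dimension $n$ are invertible. Such a $C$ is coinductively complete, by descending induction on the dimension of a cell. So the category in question is the preimage of $\mathrm{Alg}_O(\mathbf{Cat}_{(\infty,n)})$, and Lemma 4.6 applies. ∎

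Taking $O$ to be the operad for monoids, or in the convention of [BD] the terminal operad, one obtains opetopic models of monoidal and symmetric monoidal $(\infty,n)$-categories.

Call a morphism $Z\to X$ *surjective on frames* when it maps the cells in each frame of $Z$ onto the cells in the image frame. Makkai [Ma] defines two structures to be equivalent when they are joined by a span of such morphisms, a notion which does not mention universal cells.

**7.5. Corollary.** *Two $\omega$-coherent $O$-algebras $X$ and $Y$ have equivalent images under $R$ if and only if there is a span $X\leftarrow Z\to Y$ of $O$-opetopic sets whose legs are surjective on frames.*

*Proof.* By formula (1), labellings may be pulled back along morphisms of $O$-opetopic sets, one dimension at a time. Given such a span, $Z$ therefore underlies resolutions of both $RX$ and $RY$. By Theorem 7.2(2) these have the same invertible cells, and so they are equivalent by Proposition 4.5(2).

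Conversely suppose that $X$ and $Y$ both resolve $C$. Let $Z_0$ be the set of pairs $(x,y)$ of 0-cells of the same colour with equivalent labels, and choose an equivalence for each pair. Both projections are surjective. The choices identify the restrictions of the two algebras $\partial C$ to $O^{Z_0}$. So the construction may be repeated in each 1-frame of $Z$, and so on. ∎

## A. Proof of Lemma 4.6

The criterion used here is an $\infty$-categorical form of Hinich's key lemma [Hi, 1.3.6]. We represent functors by isofibrations. Say that $p:\mathcal E\to\mathcal D$ *lifts cocones* when it has the right lifting property with respect to $J\times S\subseteq J\times S^\triangleright$, for all finite posets $J$ and finite sets $S$. This property is stable under pullback, composition and limits of towers.

Let $\mathcal F$ be the $\infty$-category of surjections from a set to a space, and $t:\mathcal F\to\mathcal S$ the codomain functor. To see that $t$ lifts cocones, suppose given $J$-diagrams $X_s\to Y_s$ in $\mathcal F$ and maps $Y_s\to Y$, for $s\in S$. Choose a point in each component of each $Y(j)$, and let $F$ be the free $J$-diagram on these points. It is a diagram of sets because $J$ is an ordinary category. Then $F\sqcup\coprod_sX_s\to Y$ is the required lift.

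The functor $\mathbf{Res}\to\mathcal A$ is the limit of the tower which adjoins $X_0,X_1,\dots$ in turn. The stage adjoining $X_m$ is the pullback of $t$ along the functor which takes the coproduct, over all frames, of the spaces of objects of $C^m$. So every pullback of $\mathbf{Res}\to\mathcal A$ lifts cocones. It remains to show that a functor $p$ which lifts cocones is a localisation.

Given $\sigma:[k]\to\mathcal D$, let $L$ be the $\infty$-category of its lifts to $\mathcal E$. Taking $S$ empty shows that $L$ is non-empty. Now take $S$ to have two elements, and use the poset $J\times[k]$. This shows that any functor $J\to L$ and any constant functor map to a common third functor. Thus every functor from a finite poset to $L$ is null-homotopic. Every map from a sphere to the classifying space of $L$ is represented by such a functor, defined on an iterated barycentric subdivision of the boundary of a simplex. Hence $L$ is weakly contractible.

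Let $\mathrm{Fun}([k],\mathcal E)^w$ be the subcategory of those natural transformations which $p$ inverts. Its projection to the space $\mathrm{Fun}([k],\mathcal D)^\simeq$ has the categories $L$ as fibres, and so is a weak homotopy equivalence. By [MG, Theorem 3.8], the localisation of $\mathcal E$ at the arrows inverted by $p$ is the $\infty$-category generated by the simplicial space $[k]\mapsto|\mathrm{Fun}([k],\mathcal E)^w|$. We have just identified this with the complete Segal space of $\mathcal D$. ∎

## References

[ACP] K. Arakawa, V. Carmona and F. Pratali, Relative operads model ∞-operads, arXiv:2512.16374.

[BD] J. Baez and J. Dolan, Higher-dimensional algebra III: $n$-categories and the algebra of opetopes, *Adv. Math.* 135 (1998).

[BSP] C. Barwick and C. Schommer-Pries, On the unicity of the theory of higher categories, *J. Amer. Math. Soc.* 34 (2021).

[C1] E. Cheng, Weak $n$-categories: opetopic and multitopic foundations, *J. Pure Appl. Algebra* 186 (2004).

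[C2] E. Cheng, Opetopic bicategories: comparison with the classical theory, arXiv:math/0304285.

[C3] E. Cheng, An ω-category with all duals is an ω-groupoid, *Appl. Categ. Structures* 15 (2007).

[Ci] D.-C. Cisinski, *Higher categories and homotopical algebra*, Cambridge University Press, 2019.

[CM] D.-C. Cisinski and I. Moerdijk, Dendroidal sets and simplicial operads, *J. Topol.* 6 (2013).

[FAS] E. Finster, A. Allioux and M. Sozeau, Types are internal ∞-groupoids, *LICS* 2021.

[He] C. Hermida, Representable multicategories, *Adv. Math.* 151 (2000).

[HMP] C. Hermida, M. Makkai and J. Power, On weak higher dimensional categories I, *J. Pure Appl. Algebra* 154 (2000).

[Hi] V. Hinich, Dwyer–Kan localization revisited, *Homology Homotopy Appl.* 18 (2016).

[JFS] T. Johnson-Freyd and C. Scheimbauer, (Op)lax natural transformations, twisted quantum field theories, and "even higher" Morita categories, *Adv. Math.* 307 (2017).

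[KJBM] J. Kock, A. Joyal, M. Batanin and J.-F. Mascari, Polynomial functors and opetopes, *Adv. Math.* 224 (2010).

[Lo] F. Loubaton, The complicial model of (∞,ω)-categories, arXiv:2207.08504.

[HTT] J. Lurie, *Higher topos theory*, Princeton University Press, 2009.

[HA] J. Lurie, *Higher algebra*, 2017.

[Ma] M. Makkai, The multitopic ω-category of all multitopic ω-categories, preprint, 1999, revised 2004.

[MG] A. Mazel-Gee, The universality of the Rezk nerve, *Algebr. Geom. Topol.* 19 (2019).

[ORW] V. Ozornova, M. Rovelli and T. Walde, Cores and localizations of (∞,∞)-categories, arXiv:2603.11005.

[Pa] T. Palm, Dendrotopic sets, *Fields Inst. Commun.* 43 (2004).

[PS] D. Pavlov and J. Scholbach, Admissibility and rectification of colored symmetric operads, *J. Topol.* 11 (2018).

[Pe] K. Peng, Defect TQFTs, the generalized cobordism hypothesis, and algebraic K-theory, arXiv:2610.41105.

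[St] R. Street, The algebra of oriented simplexes, *J. Pure Appl. Algebra* 49 (1987).

[W] M. Weber, Operads as polynomial 2-monads, *Theory Appl. Categ.* 30 (2015).

*Note on the definition of saturation.* In all the results stated in the introduction and in Sections 6 and 7, "saturated" has the meaning fixed in Remark 5.5: $W=\operatorname{inv}W$, and $W$ satisfies the cancellation rule of Definition 5.1. With this meaning Lemma 5.4(1) is a tautology. The paragraph following its statement does not prove that the cancellation rule follows from Definition 2.7 alone, and no such proof is given later. We neither claim nor use that implication. Definition 2.4, and so the class of structures treated in Theorems 7.2 and 7.3, involves no cancellation hypothesis.
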